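\documentclass{amsart}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
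\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\Ws}{\mathrm{W}^*}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\avg}{avg}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title[Absorption by operator-valued free products]{Absorption of semicircular generators by operator-valued free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a tracial amalgamated free product $\cM=\cM_1*_{\cB}\cM_2$ is unchanged by adjoining $\cB$-valued semicircular elements of variance $\id_\cB$. First, under a nondegeneracy condition on bimodules, we show that $\cM\cong\cM*_\cB(\cB\vt L(\F_\infty))$ by an isomorphism fixing $\cB$ if and only if $(\cB'\cap\cM)'\cap\cM=\cB$. The base $\cB$ is arbitrary, and the inclusions $\cB\subseteq\cM_i$ may be irreducible and of infinite index. The case $\cB=\C$ gives the recent isomorphism of the free group factors, which the proof does not use. Second, we classify all crossed products of an arbitrary tracial von Neumann algebra by nonabelian free groups, up to isomorphisms fixing the base. Finally, for a factor $\cB$, we identify the convolution powers of the semicircular law of finite-index type that are absorbed by $\cM$.
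\end{abstract}

\maketitle

\section{Introduction}

In classical probability, the algebra generated by $n$ independent Gaussian variables does not remember $n$, since all atomless standard probability spaces are isomorphic. In free probability, $n$ free semicircular variables generate the free group factor $L(\F_n)$, and the corresponding question was open for decades. Compression by a projection shows that the number of free variables is in some respects a continuous parameter. For laws, this is Nica and Speicher's model for free convolution powers \cite{NS1996}. For algebras, it is the theory of interpolated free group factors of Dykema and R\u{a}dulescu \cite{Dykema1994,Radulescu1994}. In 2026, OpenAI \cite{OpenAI2026} showed that the parameter is in fact invisible: the factors $L(\F_n)$, $2\le n\le\infty$, are all isomorphic.

In operator-valued free probability \cite{Voiculescu1995}, the scalars are replaced by an algebra $\cB$, and the number of free copies by a completely positive map $\eta:\cB\to\cB$. Convolution powers $\mu^{\boxplus\eta}$ were introduced in \cite{ABFN2013} and realized by operators in \cite{Shlyakhtenko2013}. Charlesworth and Jekel \cite{CJ2025} unified these models and related the case $\eta=n\id$ to the $n$-fold free product by an isomorphism of correspondences. We ask how much of this data is remembered by the von Neumann algebra that the variables generate over $\cB$. The scalar answer cannot carry over unchanged. For example, if $\F_n$ acts freely and ergodically on a probability space $X$, then the $\cB$-valued free product $L^\infty(X)\rtimes\F_n$, with $\cB=L^\infty(X)$, does remember $n$ \cite{Gaboriau2002,Popa2006,PV2014}.

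Our first main result, Theorem~\ref{thm: absorption}, gives the operator-valued form of the isomorphism theorem. Let $\cM=\cM_1*_\cB\cM_2$ be a tracial amalgamated free product, and let $\hM=\cM*_\cB(\cB\vt L(\F_\infty))$ be obtained by adjoining infinitely many free semicircular elements of variance $\id_\cB$. We assume that the product is \emph{nondegenerate}, meaning that alternating words of some even length contain two independent vectors commuting with $\cB$. For $\cB=\C$ this excludes only trivial products and $\C^2*\C^2$. We then show that
\[
\cM\cong\hM\ \text{ by an isomorphism fixing }\cB\quad\Longleftrightarrow\quad(\cB'\cap\cM)'\cap\cM=\cB.
\]
In that case there is even a unitary $u$, as close to $1$ in $L^2$ as we like, such that $\cM_1$ and $u\cM_2u^*$ are free over $\cB$ and generate all of $\hM$.

Our second main result, Theorem~\ref{thm: crossed products}, is a complete classification of the crossed products $\cB\rtimes\F_n$, $2\le n\le\infty$, up to isomorphisms fixing $\cB$. Both $\cB$ and the trace-preserving action are arbitrary. The only invariants are the full group of the action and the central projection on which the action is free. In particular, if $\cB$ is a factor and $\F_n\to\Out(\cB)$ is not injective, then $\cB\rtimes\F_n$ depends only on the image of this homomorphism. As a further application, Theorem~\ref{thm: semicircular} describes which convolution powers of the standard semicircular law, among those built from finite-index bimodules, can be adjoined to $\cM$ without changing it.

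The overall strategy is the one invented in \cite{OpenAI2026}: a trace-preserving polynomial flow barely moves the old generators while exchanging a new generator with a long word, and an iteration turns this into an isomorphism. Shlyakhtenko \cite{Shlyakhtenko2026} recast the argument in terms of semicircular variables and derivations, with applications to free complementation. Further developments, including versions that keep a subalgebra fixed, appear in \cite{Limit2026,Betti2026}. To our knowledge, these arguments use derivations with values in the coarse bimodule and approximately invert the derivative of the long word. Here the new generator has to commute with $\cB$, so the relevant bimodule is $L^2(\cM)\otimes_\cB L^2(\cM)$. It may also happen that $\cB'\cap\cM_1=\cB'\cap\cM_2=\C$, so that everything commuting with $\cB$ comes from long words.

Our argument inverts nothing. We couple the new generator $S$ to a random superposition $w$ of long words, so that to first order $S$ is rotated toward $w$ through a small angle. Repeating this with longer and longer words drains $S$ into $\cM$, much as a heat bath drains energy from a particle. The one estimate needed is an $L^2$ bound on the second derivative of $S$ along the flow. The higher-order errors are removed by mixing $S$ with an unused generator and by averaging over the unitary group of $\cB'\cap\cM$. We make no claim about degenerate products or non-tracial expectations, and our non-isomorphism statements concern only isomorphisms that fix $\cB$.

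Section~\ref{sec: prelim} fixes notation and produces the words that we need. Section~\ref{sec: absorption} proves the absorption theorem. Section~\ref{sec: crossed} treats crossed products, and Section~\ref{sec: powers} returns to convolution powers.

\section{Preliminaries}\label{sec: prelim}

\subsection{$\cB$-valued free products}

All von Neumann algebras have separable predual and carry a faithful normal tracial state $\tau$, which is preserved by all inclusions, conditional expectations and isomorphisms. We fix $\cB$, with center $\cZ$. An isomorphism is \emph{over $\cB$} if it is the identity on $\cB$. We write $E$ for the expectation onto $\cB$ from any larger algebra, and $\ip{x,y}=E(x^*y)$.

An operator or vector is \emph{$\cB$-central} if it commutes with $\cB$. If $x$ is $\cB$-central, then $E(xy)=E(yx)$. If $y$ is $\cB$-central as well, then $\ip{x,y}$ is affiliated with $\cZ$. An $L^2$ vector $f$ is \emph{$c$-bounded} if $\norm{fb}_2\le c\norm{b}_2$ for $b\in\cB$, or equivalently $\ip{f,f}\le c^2$. In this case
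\begin{equation}\label{eq: bounded}
\norm{\ip{f,y}}_2\le c\norm{y}_2\qquad\text{for all }y.
\end{equation}
Weak limits of $c$-bounded vectors are $c$-bounded.

Let $\cM=\cM_1*_\cB\cM_2$ and $\cH_i=L^2(\cM_i)\ominus L^2(\cB)$. A \emph{reduced word of type} $(i_1,\dots,i_n)$, where consecutive indices differ, is a product $x_1\cdots x_n$ with $x_j\in\cM_{i_j}\cap\ker E$. Such words span a dense subspace of a copy of $\cH_{i_1}\otimes_\cB\dots\otimes_\cB\cH_{i_n}$. These copies and $L^2(\cB)$ form an orthogonal decomposition of $L^2(\cM)$. We write $(1,2)^k$ for the type $(1,2,\dots,1,2)$ of length $2k$.

The $*$-algebra generated by algebras that are free over $\cB$ is their algebraic amalgamated free product. Indeed, suppose that $\sum_ix_i\otimes y_i$ has norm zero, and let $q\in M_N(\cB)$ be the support of the matrix $(\ip{x_i,x_j})$. The row $x$ and the column $y$ satisfy $x=xq$ and $qy=0$, so the tensor already vanishes algebraically. We may therefore define derivations by prescribing them on each factor.

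\subsection{$\cB$-valued semicircular systems}\label{subsec: semicircular}

A \emph{real} bimodule over a tracial von Neumann algebra $\cN$ is a Hilbert bimodule $\cL$ with an antiunitary involution that exchanges the left and right actions. Shlyakhtenko's construction \cite{Shlyakhtenko1999} (see also \cite{KV2019}) associates to $\cL$ a tracial algebra $\Phi(\cN,\cL)$, generated by $\cN$ and an $\cN$-valued semicircular family. Its $L^2$ space is the Fock space $\bigoplus_{n\ge0}\cL^{\otimes_\cN n}$, and we call $n$ the \emph{degree}. Isomorphic real bimodules give algebras that are isomorphic over $\cN$, and direct sums give free products over $\cN$. For $\cB\subseteq\cM$ and a real $\cB$-bimodule $\cH$,
\begin{equation}\label{eq: induction}
\cM*_\cB\Phi(\cB,\cH)=\Phi(\cM,\Ind\cH),\qquad\Ind\cH=L^2(\cM)\otimes_\cB\cH\otimes_\cB L^2(\cM).
\end{equation}

In particular, let $S_1,S_2,\dots$ be free standard semicircular generators of $L(\F_\infty)$ inside
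\[
\hM=\cM*_\cB(\cB\vt L(\F_\infty)).
\]
They form an $\cM$-valued semicircular family with covariance $E_\cM(S_ixS_j)=\delta_{ij}E(x)$. For a single such generator $S$, the closed span of $\cM S\cM$ is $\cK=L^2(\cM)\otimes_\cB L^2(\cM)$. For a monomial $p$ in $S$ and elements of $\cM$, we have
\begin{equation}\label{eq: recursion}
\tau(Sp)=\sum_{p=p_1Sp_2}\tau\bigl(E(p_1)E(p_2)\bigr).
\end{equation}

For $f\in L^2(\Ws(\cM,S))$, we write $f(S')$ for the corresponding vector when $S$ is replaced by another such generator $S'$, and $f^{(n)}$ for the component of degree $n$. If $S^\flat=sS_1+\sqrt{1-s^2}\,S_j$ with $j>1$, then the Fock space description gives
\begin{equation}\label{eq: Mehler}
E_{\Ws(\cM,S_1,\dots,S_{j-1})}\bigl(f(S^\flat)\bigr)=\sum_{n\ge0}s^nf^{(n)}(S_1).
\end{equation}

\subsection{$\cB$-central words}

\begin{definition}\label{def: nondegenerate}
The product $\cM_1*_\cB\cM_2$ is \emph{nondegenerate} if every nonzero projection in $\cZ$ dominates a nonzero projection $z\in\cZ$ such that, for some $k\ge1$, the $\cB$-bimodule $L^2(\cB z)\oplus L^2(\cB z)$ embeds in $(\cH_1\otimes_\cB\cH_2)^{\otimes_\cB k}$.
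\end{definition}

When $\cB$ is a factor, this says that one of these tensor powers contains two copies of the trivial bimodule. Our flows will be polynomial, so we need to replace $\cB$-central vectors by finite sums of words.

\begin{lemma}\label{lem: letters}
Suppose that $\cM_1*_\cB\cM_2$ is nondegenerate, and let $\epsilon>0$. There are a projection $z\in\cZ$ with $\tau(1-z)<\epsilon$, an integer $k\ge1$, and $\cB$-central elements $e_1,e_2\in\cM$ that are finite sums of reduced words of type $(1,2)^k$ and satisfy $\ip{e_i,e_j}=\delta_{ij}z$.
\end{lemma}

\begin{proof}
We first show that every bounded $\cB$-central vector $\xi\in\cH_{i_1}\otimes_\cB\dots\otimes_\cB\cH_{i_n}$ is an $L^2$ limit of $\cB$-central finite sums of reduced words of the same type.

For $1\le j<n$, let $\cN_j$ be the commutant of the right action of $\cB$ on $\cH_{i_1}\otimes_\cB\dots\otimes_\cB\cH_{i_j}$, with its canonical semifinite trace. The vector functional of $\xi$ on $\cN_j\otimes1$ is invariant under conjugation by unitaries of $\cB$ acting on the left. Its density therefore commutes with the left action. Take a spectral projection of the density away from $0$, and cut it by a central projection of $\cN_j$. This gives a projection $p_j$ with $(p_j\otimes1)\xi$ as close to $\xi$ as we like, whose range $\cX_j$ is a sub-bimodule that is finitely generated on the right. Write $\cX_j=q_jL^2(\cB)^{\oplus N_j}$, with left action $\varphi_j:\cB\to q_jM_{N_j}(\cB)q_j$, and put $\cX_0=\cX_n=L^2(\cB)$.

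The vector $\xi'=(p_1\otimes1)\cdots(p_{n-1}\otimes1)\xi$ is close to $\xi$. It equals $(V_1\otimes1)\cdots(V_{n-1}\otimes1)V_n(1)$ for bounded bimodule maps $V_j:\cX_j\to\cX_{j-1}\otimes_\cB\cH_{i_j}$. Here $V_1$ is the inclusion, $V_j$ is the restriction of $p_{j-1}\otimes1$ for $1<j<n$, and $V_n(b)=(p_{n-1}\otimes1)\xi b$. Each $V_j$ is multiplication by a matrix $v_j$ with entries in $\cH_{i_j}$, such that $\varphi_{j-1}(b)v_j=v_j\varphi_j(b)$. Regard $v_j$ as an operator affiliated with matrices over $\cM_{i_j}$. Since $|v_j|$ commutes with $\varphi_j(\cB)$, the matrix
\[
v_{j,t}=(\id-E)\bigl(v_j1_{[0,t]}(|v_j|)\bigr)
\]
satisfies the same intertwining relation, and its entries lie in $\cM_{i_j}\cap\ker E$. The corresponding bimodule maps have norm at most $\norm{V_j}$ and converge strongly to $V_j$. Thus $v_{1,t}\cdots v_{n,t}$ is a $\cB$-central sum of reduced words, and it tends to $\xi'$ as $t\to\infty$.

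Now approximate in this way the two generators of a copy of $L^2(\cB z)\oplus L^2(\cB z)$. The Gram matrix of the approximants lies in $M_2(\cZ)$, and it is invertible on some nonzero projection of $\cZ z$. There we can orthonormalize. By exhaustion, we get finitely many orthogonal projections in $\cZ$, of total trace greater than $1-\epsilon$, each carrying a pair $e_1,e_2$ as in the statement. Replacing $(e_1,e_2)$ by $(e_1^p,e_2^p)$ preserves orthonormality and multiplies $k$ by $p$. So we may take the same $k$ on every piece and add the pairs.
\end{proof}

\section{Absorption of semicircular generators}\label{sec: absorption}

The algebra $\hM$ contains many elements commuting with $\cB$, so $\cM$ can be isomorphic to $\hM$ over $\cB$ only if $\cB'\cap\cM$ is large. The next theorem says exactly how large it must be.

\begin{theorem}\label{thm: absorption}
Let $\cM=\cM_1*_\cB\cM_2$ be a nondegenerate tracial amalgamated free product, and let $\hM=\cM*_\cB(\cB\vt L(\F_\infty))$. The following are equivalent.
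\begin{enumerate}[(1)]
\item $(\cB'\cap\cM)'\cap\cM=\cB$.
\item $\cM$ and $\hM$ are isomorphic over $\cB$.
\item For every $\epsilon>0$, there is a unitary $u\in\cB'\cap\hM$ with $\norm{u-1}_2<\epsilon$ such that $\cM_1$ and $u\cM_2u^*$ are free over $\cB$ and generate $\hM$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\cB=\C$, condition (1) says that $\cM$ is a factor. Taking $\cM_1=\cM_2=L(\Z)$ gives $L(\F_2)\cong L(\F_\infty)$. Conversely, if $\cB\vt L(\F_2)$ is a free factor of $\cM$ over $\cB$, then (2) follows at once from \cite{OpenAI2026}. In general no such factor is in sight. For instance, let $\Z/2*\Z/3$ act on a II$_1$ factor $\cB$ through an outer action of an infinite proper quotient in which both cyclic groups survive. Both vertex algebras then contain $\cB$ irreducibly, and the $\cB$-central words come from the relations of the quotient, which may all be very long. Proposition~\ref{prop: free products of groups} shows that the theorem applies.
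\end{remark}

We put $\cR=\cB'\cap\cM$. The proof has three parts: constructing flows, estimating them, and using them to move the generators $S_j$ into $\cM$.

\subsection{Trace-preserving flows}

Let $S$ be one semicircular generator as in \S\ref{subsec: semicircular}, and let $\cP$ be the $*$-algebra generated by $\cM_1$, $\cM_2$ and $S$. For $\cB$-central $Z,w\in\cP$, let $D[Z,w]$ be the derivation of $\cP$ with
\[
a\mapsto0\quad(a\in\cM_1),\qquad b\mapsto Zb-bZ\quad(b\in\cM_2),\qquad S\mapsto w.
\]
The action on $\cM_2$ is that of Voiculescu's liberation derivation \cite{Voiculescu1999}. Note that $\bigl(D[Z,w](p^*)\bigr)^*=D[-Z^*,w^*](p)$.

\begin{lemma}\label{lem: divergence}
Let $x,y\in\cR$ be finite sums of reduced words of types $(1,2)^m$ and $(1,2)^n$, where $m,n\ge1$. Then $\tau\circ D[x^*Sy^*,y^*x^*]=0$ and $\tau\circ D[-ySx,xy]=0$.
\end{lemma}

\begin{proof}
The second identity follows from the first by taking adjoints. Adjoin another free semicircular generator $S'$. For $r\in\cP$ put
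\[
\psi(r)=\tau\bigl(S'\,D[x^*S'y^*,0](r)\bigr),
\]
where the derivation is defined by the same rule and kills both $S$ and $S'$. We claim that $\psi(r)=-\tau(ry^*x^*)$.

View $\cP$ as the free product of $\cM_2$ with the algebra generated by $\cM_1$ and $S$, and assign types accordingly. Both sides of the claim vanish on $\cB$. If $r$ is a reduced word, then
\[
\psi(r)=\sum\pm\,\tau\bigl(E(r_1x^*)E(y^*r_2)\bigr).
\]
The sum runs over the cuts $r=r_1r_2$ adjacent to a letter of $\cM_2$, and the sign is negative when that letter ends $r_1$. A term can be nonzero only if $r_1$ has the type of $x$ and $r_2$ has the type of $y$. So both sides of the claim vanish unless $r$ has type $(1,2)^{m+n}$. In that case exactly one cut contributes, with a negative sign. For this cut, freeness and $\cB$-centrality give
\[
\tau(r_1r_2y^*x^*)=\tau\bigl(r_1E(r_2y^*)x^*\bigr)=\tau\bigl(E(r_2y^*)E(x^*r_1)\bigr)=\tau\bigl(E(r_1x^*)E(y^*r_2)\bigr).
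\]
This proves the claim.

Now let $p\in\cP$ be a monomial. Each term of $D[x^*Sy^*,0](p)$ is $\pm p$ with $x^*Sy^*$ inserted somewhere. Apply \eqref{eq: recursion} and traciality to the inserted $S$. It is paired with one occurrence of $S$ in $p$, and the contribution is the trace obtained by replacing both paired letters by $S'$. Hence
\[
\tau\bigl(D[x^*Sy^*,0](p)\bigr)=\sum_{p=p_1Sp_2}\psi(p_2p_1)=-\sum_{p=p_1Sp_2}\tau(p_1y^*x^*p_2)=-\tau\bigl(D[0,y^*x^*](p)\bigr).\qedhere
\]
\end{proof}

Trace-preserving polynomial derivations can be exponentiated. This goes back to Voiculescu \cite{Voiculescu2002}, and close versions are used in \cite{OpenAI2026} and \cite[Lemma 2.4]{Shlyakhtenko2026}.

\begin{lemma}\label{lem: flow}
Let $D=D[Z,w]$, where $Z^*=-Z$, $w^*=w$ and $\tau\circ D=0$. There is a one-parameter group $(\beta_t)$ of automorphisms of $\Ws(\cM,S)$ with $\frac{d}{dt}\beta_t(p)=\beta_t(Dp)$ in norm for all $p\in\cP$. It fixes $\cM_1$ pointwise, and on $\cM_2$ it agrees with $\Ad u_t$ for unitaries $u_t$ satisfying $\norm{u_t-1}_2\le|t|\norm{Z}_2$.
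\end{lemma}

\begin{proof}
The elements $Z$ and $w$ are finite sums of monomials. So there are constants $L$ and $\ell$ such that every monomial $p$ with $n$ letters satisfies
\[
\norm{D^jp}\le C_p\,L^j\,n(n+\ell)\cdots(n+(j-1)\ell).
\]
Thus $\beta_t(p)=\sum_jt^jD^jp/j!$ converges absolutely for $|t|<1/(L\ell)$, for every $p\in\cP$. It defines a trace-preserving $*$-homomorphism, which extends normally to $\Ws(\cM,S)$. The series give $\beta_s\beta_t=\beta_{s+t}$ for small $s$ and $t$, so these maps are automorphisms and extend to a group. Finally, solve $\dot u_t=\beta_t(Z)u_t$ with $u_0=1$. Then $u_t$ is unitary, $\norm{\dot u_t}_2=\norm{Z}_2$, and $u_t^*\beta_t(b)u_t$ has derivative zero for $b\in\cM_2$.
\end{proof}

\subsection{Estimates for long words}

Call a pair $(X_1,X_2)$ of bounded operators on a Hilbert space \emph{triangular} with respect to a projection $P$ if, relative to $P$ and $1-P$,
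\[
X_i=\begin{bmatrix}a_i&b_i\\0&c_i\end{bmatrix},
\]
where $a_1,a_2$ are contractions with orthogonal ranges, and so are $c_1^*,c_2^*$. The adjoint pair is then triangular with respect to $1-P$. In what follows, $\avg$ denotes the uniform average over words in the alphabet $\{1,2\}$ of the relevant length.

\begin{lemma}\label{lem: square function}
Let $(X_1,X_2)$ and $(Y_1,Y_2)$ be triangular with respect to $P_X$ and $P_Y$. Suppose that the $*$-algebras generated by $X_1,X_2,P_X$ and by $Y_1,Y_2,P_Y$ commute. For $\alpha\in\{1,2\}^m$, let
\[
A_\alpha=\sum_{j=1}^{m-1}X_{\alpha_m}\cdots X_{\alpha_{j+1}}\,Y_{\alpha_1}\cdots Y_{\alpha_j}.
\]
Then $\norm{\avg_\alpha A_\alpha^*A_\alpha}\le Cm$ and $\norm{\avg_\alpha A_\alpha A_\alpha^*}\le Cm$, with $C$ independent of $m$.
\end{lemma}

\begin{proof}
For a word $\gamma$ of length $t$, put $X(\gamma)=X_{\gamma_t}\cdots X_{\gamma_1}$ and $Y(\gamma)=Y_{\gamma_1}\cdots Y_{\gamma_t}$. If $a_i,b_i,c_i$ are the blocks of $Y_i$, then
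\[
Y(\gamma)=a_{\gamma_1}\cdots a_{\gamma_t}+c_{\gamma_1}\cdots c_{\gamma_t}+\sum_{i=1}^ta_{\gamma_1}\cdots a_{\gamma_{i-1}}b_{\gamma_i}c_{\gamma_{i+1}}\cdots c_{\gamma_t}.
\]
Since $c_1^*c_1+c_2^*c_2\le1$, the triangle inequality for columns gives
\[
\norm{\avg_\gamma Y(\gamma)^*Y(\gamma)}^{1/2}\le2+\max_i\norm{b_i}\sum_{r\ge0}2^{-r/2}.
\]
The same argument applies to $X$ and to the adjoint pairs. So the averages of $X(\gamma)^*X(\gamma)$, $X(\gamma)X(\gamma)^*$, $Y(\gamma)^*Y(\gamma)$ and $Y(\gamma)Y(\gamma)^*$ all have norm at most a constant $C_0$ independent of $t$.

Next let $\Theta=\frac12(X_1^*Y_1+X_2^*Y_2)$, so that $\avg_\gamma X(\gamma)^*Y(\gamma)=\Theta^t$. This operator is block triangular for the four products of $P_X,1-P_X$ with $P_Y,1-P_Y$. Each diagonal block has the form $\frac12(x_1y_1+x_2y_2)$, where the $x_i$ are contractions commuting with the $y_i$, and $(y_1,y_2)$ is a row or a column contraction. Its norm is at most $2^{-1/2}$. Therefore $\sum_t\norm{\Theta^t}<\infty$.

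Let $A_{\alpha,j}$ be the $j$th summand of $A_\alpha$. For $j'=j+t\ge j$, split $\alpha$ into consecutive words $\pi,\gamma,\omega$ of lengths $j$, $t$ and $m-j'$. Then
\[
A_{\alpha,j}=X(\omega)Y(\pi)X(\gamma),\qquad A_{\alpha,j'}=X(\omega)Y(\pi)Y(\gamma).
\]
Averaging over the three words, we obtain
\begin{align*}
\avg_\alpha A_{\alpha,j}^*A_{\alpha,j'}&=\Bigl(\avg_\pi Y(\pi)^*Y(\pi)\Bigr)\,\Theta^t\,\Bigl(\avg_\omega X(\omega)^*X(\omega)\Bigr),\\
\avg_\alpha A_{\alpha,j'}A_{\alpha,j}^*&=\avg_{\pi,\omega}\,X(\omega)Y(\pi)\,\Theta^t\,Y(\pi)^*X(\omega)^*.
\end{align*}
Both have norm at most $C_0^2\norm{\Theta^t}$. Summing over $j$ and $j'$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop: bath}
Let $z,e_1,e_2$ be as in Lemma~\ref{lem: letters}. There are a constant $K\ge1$ and, for $m\ge2$, $\cB$-central elements $w_m=w_m^*\in\cP\cap\cM$ and $Z_m=-Z_m^*\in\cP$, such that $D_m=D[Z_m,w_m]$ satisfies $\tau\circ D_m=0$ and
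\[
\ip{w_m,w_m}=z,\qquad w_m\to0\text{ weakly in }L^2,\qquad\norm{Z_m}_2\to0,\qquad\norm{D_mw_m}_2\le K.
\]
\end{proposition}

\begin{proof}
For $\alpha\in\{1,2\}^m$, write $e_\alpha=e_{\alpha_1}\cdots e_{\alpha_m}$. Let $e_{\alpha,\le j}$ and $e_{\alpha,>j}$ be the products of its first $j$ and last $m-j$ factors. Given signs $\varepsilon_\alpha$, set
\[
\zeta=2^{-m/2}\sum_\alpha\varepsilon_\alpha e_\alpha,\qquad W=\frac{2^{-m/2}}{m-1}\sum_\alpha\varepsilon_\alpha\sum_{j=1}^{m-1}e_{\alpha,>j}\,S\,e_{\alpha,\le j},
\]
and
\[
w_m=\frac{\zeta+\zeta^*}{\sqrt2},\qquad Z_m=\frac{W^*-W}{\sqrt2}.
\]
Lemma~\ref{lem: divergence} gives $\tau\circ D_m=0$. The $e_\alpha$ satisfy $\ip{e_\alpha,e_{\alpha'}}=\delta_{\alpha\alpha'}z$, and their adjoints have a different type. So $\ip{w_m,w_m}=z$, and the $w_m$ are mutually orthogonal. The terms of $W$ are orthogonal, so $\norm{W}_2^2\le1/(m-1)$. It remains to choose the signs so that the last bound holds.

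Let $\partial=D[S,0]$. It maps $\cP\cap\cM$ into $\cK$. The vector $\partial e_\alpha$ is a sum of $2km$ terms, one for each cut adjacent to a letter of $\cM_2$. These terms are orthogonal and have norm at most $1$, so $\norm{\partial e_\alpha}_2^2\le2km$. For $r_1,r_2\in\cR$, define the operator $T_{r_1Sr_2}$ on $\cK$ by $xSy\mapsto xr_1Sr_2y$, and extend linearly in the subscript. Then $D_m\zeta=T_{Z_m}\partial\zeta$. As $D_m$ is a $*$-derivation,
\begin{equation}\label{eq: two terms}
\norm{D_mw_m}_2\le\norm{T_W\partial\zeta}_2+\norm{T_{W^*}\partial\zeta}_2.
\end{equation}

Left multiplication by $e_1,e_2$ on $L^2(\cM)$ is a triangular pair, with respect to the projection $P$ onto the words that begin in $\cM_1$. Indeed, on the range of $P$, multiplication by $e_i$ is the creation operator $\xi\mapsto e_i\otimes\xi$. On the range of $1-P$, multiplication by $e_i^*$ is the creation operator $\xi\mapsto e_i^*\otimes\xi$. Also $\ip{e_i^*,e_j^*}=\ip{e_j,e_i}=\delta_{ij}z$. Right multiplication is triangular in the same way. All these operators and projections are $\cB$-bimodular. Thus Lemma~\ref{lem: square function} applies on $\cK$ to $X_i=T_{e_iS}$ and $Y_i=T_{Se_i}$. In its notation,
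\[
T_W\partial\zeta=\frac{2^{-m}}{m-1}\sum_{\alpha,\alpha'}\varepsilon_\alpha\varepsilon_{\alpha'}A_\alpha\partial e_{\alpha'}.
\]

Choose the signs independently and uniformly. Expanding the square and applying the Cauchy--Schwarz inequality,
\begin{align*}
(m-1)^2\,\mathbb{E}\norm{T_W\partial\zeta}_2^2
&\le\norm[\Big]{\avg_\alpha A_\alpha\partial e_\alpha}_2^2+2\avg_{\alpha,\alpha'}\norm{A_\alpha\partial e_{\alpha'}}_2^2\\
&\le\Bigl(\norm[\big]{\avg_\alpha A_\alpha A_\alpha^*}+2\norm[\big]{\avg_\alpha A_\alpha^*A_\alpha}\Bigr)\avg_\alpha\norm{\partial e_\alpha}_2^2\le6Ckm^2.
\end{align*}
The operator $T_{W^*}$ has the same form, with $e_i^*$ in place of $e_i$ and each word $\alpha$ reversed, so it obeys a bound of the same kind. By \eqref{eq: two terms}, some choice of signs gives $\norm{D_mw_m}_2\le K$ with $K$ independent of $m$.
\end{proof}

\subsection{Moving the generators}

Call an automorphism $\gamma$ of $\hM$ \emph{admissible} if it has the following three properties:
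\begin{itemize}
\item it fixes $\cM_1$ pointwise;
\item it agrees on $\cM_2$ with $\Ad u$ for some unitary $u\in\hM$, which is necessarily $\cB$-central;
\item for some $J$, it preserves $\Ws(\cM,S_1,\dots,S_J)$ and fixes $S_j$ for all $j>J$.
\end{itemize}
Let $|\gamma|$ be the infimum of $\norm{u-1}_2$ over such $u$. If $u,u'$ implement $\gamma,\gamma'$ on $\cM_2$, then $\gamma(u')u$ implements $\gamma\gamma'$ and $\gamma^{-1}(u^*)$ implements $\gamma^{-1}$. So the admissible automorphisms form a group, with $|\gamma\gamma'|\le|\gamma|+|\gamma'|$ and $|\gamma^{-1}|=|\gamma|$. For each $x\in\cM$, we have $\norm{\gamma(x)-x}_2\to0$ as $|\gamma|\to0$. This is clear for words, and it follows in general by density. All distances below are taken in $L^2$.

\begin{proposition}\label{prop: transfer}
Suppose that $\cM$ is nondegenerate and $\cR'\cap\cM=\cB$. Let $C=(S_1+iS_2)/\sqrt2$. For every $\epsilon>0$ and every $J$, there is an admissible $\gamma$ fixing $S_3,\dots,S_J$ such that $|\gamma|<\epsilon$ and $\dist(\gamma(C),\cM)<\epsilon$.
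\end{proposition}

\begin{proof}
Let $\cG$ be the set of admissible $\gamma$ that fix $S_3,\dots,S_J$ and satisfy $|\gamma|<\epsilon$. Fix $\kappa,\delta\in(0,1)$ with $1-\kappa+\delta<\epsilon^2$, and define
\[
\Psi(y)=\norm{E_\cM(y)}_2^2+\kappa\norm{\ip{C,y}}_2^2,\qquad y\in L^2(\hM).
\]
We will find $c>0$ with the following property.
\begin{itemize}
\item[$(*)$] If $\gamma\in\cG$ and $\norm{\ip{C,\gamma(C)}}_2^2\ge\delta$, then $\Psi(\gamma'(C))\ge\Psi(\gamma(C))+c$ for some $\gamma'\in\cG$.
\end{itemize}
This suffices. Indeed, choose $\gamma\in\cG$ such that $\Psi(\gamma(C))$ is at least $\Psi(C)=\kappa$ and is less than $c$ away from its supremum over $\cG$. By $(*)$, we have $\norm{\ip{C,\gamma(C)}}_2^2<\delta$. Hence $\norm{E_\cM(\gamma(C))}_2^2\ge\kappa-\delta$, and $\dist(\gamma(C),\cM)^2\le1-\kappa+\delta$.

\smallskip
\emph{Step 1: weak limits of the flows.} Use Lemma~\ref{lem: letters} with $\tau(1-z)<\delta/2$, and take $K,w_m,Z_m$ from Proposition~\ref{prop: bath}. Let $\beta^m_t$ be the flows from Lemma~\ref{lem: flow}, and put $\theta=(1-\kappa)\delta/(4K)$. After passing to a subsequence, we have weak limits
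\[
\beta^m_{-\theta}(S)-S\to f,\qquad\beta^m_{-\theta}(w_m)\to h
\]
in $L^2(\Ws(\cM,S))$. Here $f$ is $2$-bounded and $h$ is $1$-bounded. Both are orthogonal to $\cM$, because $\beta^m_\theta(x)\to x$ for $x\in\cM$, while $S\perp\cM$ and $w_m\to0$ weakly.

The elements $\ip{f,S}$ and $\ip{h,S}$ of $\cZ$ are self-adjoint. We claim that
\begin{equation}\label{eq: scalar estimates}
\ip{f,S}\ge-\tfrac12\theta^2z,\qquad\norm{\ip{h,S}-\theta z}_2\le\tfrac12K\theta^2.
\end{equation}
For the first inequality, every projection $q\in\cZ$ satisfies
\[
-2\tau\bigl(q\ip{\beta^m_{-\theta}(S)-S,S}\bigr)=\norm{q(\beta^m_{-\theta}(S)-S)}_2^2\le\theta^2\norm{qw_m}_2^2=\theta^2\tau(qz).
\]
For the second, $\ip{\beta^m_{-\theta}(w_m),S}=\ip{w_m,\beta^m_\theta(S)}$, and Taylor's formula gives
\[
\norm{\beta^m_\theta(S)-S-\theta w_m}_2\le\tfrac12\theta^2\norm{D_mw_m}_2\le\tfrac12K\theta^2.
\]
Now apply \eqref{eq: bounded} and let $m\to\infty$.

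\smallskip
\emph{Step 2: mixing with an unused generator.} Let $y\in\Ws(\cM,S_1,\dots,S_{j-1})$ with $\norm{y}_2=1$, where $j>\max(J,2)$. Put $\lambda=\ip{C,y}$. For $0<s<1$, let
\[
S^\flat=sS_1+\sqrt{1-s^2}\,S_j,\qquad S^\sharp=\sqrt{1-s^2}\,S_1-sS_j.
\]
Let $\beta_m$ be the automorphism of $\hM$ that acts as $\beta^m_\theta$ on $\Ws(\cM,S^\flat)$ and fixes $S^\sharp$ and all $S_i$ with $i\ne1,j$. It is admissible, and $|\beta_m|\to0$.

Since $S_1=sS^\flat+\sqrt{1-s^2}\,S^\sharp$, we have $\beta_m^{-1}(C)=C+\frac{s}{\sqrt2}(\beta_m^{-1}(S^\flat)-S^\flat)$. By \eqref{eq: Mehler} and $f^{(0)}=0$, the elements $\ip{C,\beta_m(y)}$ converge weakly in $L^2(\cB)$ to
\[
\lambda+\frac{s}{\sqrt2}\ip{f(S^\flat),y}=\lambda+\frac{s^2}{\sqrt2}\ip{f^{(1)}(S_1),y}+\rho,\qquad\norm{\rho}_2\le\sqrt2\,s^3.
\]

Next put $x=E_\cM(y)$. We have $\beta_m^{\pm1}(x)\to x$ and $y-x\perp\cM$. Therefore, using \eqref{eq: bounded} for $w_m\in\cM$,
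\[
\norm{E_\cM\beta_m(y)}_2^2=\norm{x}_2^2+\norm{E_\cM\beta_m(y-x)}_2^2+o(1)\ge\norm{x}_2^2+\norm{\ip{w_m,\beta_m(y-x)}}_2^2+o(1).
\]
The elements $\ip{w_m,\beta_m(y-x)}$ converge weakly to
\[
\ip{h(S^\flat),y}=s\ip{h^{(1)}(S_1),y}+\rho',\qquad\norm{\rho'}_2\le s^2.
\]
Weak lower semicontinuity of the norm now gives
\begin{equation}\label{eq: gain}
\liminf_m\Psi(\beta_m(y))\ge\Psi(y)+s^2G_\lambda(y)-5s^3,
\end{equation}
where
\[
G_\lambda(y)=\norm{\ip{h^{(1)}(S_1),y}}_2^2+\sqrt2\,\kappa\re\tau\bigl(\lambda^*\ip{f^{(1)}(S_1),y}\bigr).
\]
For fixed $\lambda$, the function $G_\lambda$ is convex and continuous on $L^2(\hM)$. It depends only on the component of its argument in the closed span $\cL$ of $\cM C\cM$ and $\cM C^*\cM$.

\smallskip
\emph{Step 3: averaging over $\cR$.} Let $v=(v_1,v_2)$ be a pair of unitaries in $\cR$. The element $v_1Cv_2$ is $\cM$-valued circular, with the same covariances as $C$. So there is an automorphism $\sigma_v$ of $\hM$ that sends $C$ to $v_1Cv_2$ and fixes $\cM$ and $S_3,S_4,\dots$. It is admissible, with $|\sigma_v|=0$. The operators
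\[
U_v(y)=v_1^*\sigma_v(y)v_2^*
\]
form a group of $\cB$-bimodular unitaries on $L^2(\hM)$. They fix $C$, and they preserve $L^2(\cM)$, the subspace $\cL$, and the function $\Psi$.

We determine their fixed vectors in $\cL$. They preserve the closed spans of $\cM C\cM$ and $\cM C^*\cM$ separately. On the second, $U_{(i,1)}=-1$. On the first, which is a copy of $L^2(\cM)\otimes_\cB L^2(\cM)$, we have
\[
U_v(xCx')=(v_1^*xv_1)\,C\,(v_2x'v_2^*).
\]
Since $\cR'\cap\cM=\cB$, the expectation $E$ on $L^2(\cM)$ is a strong limit of convex combinations of conjugations by unitaries of $\cR$. So the fixed vectors in $\cL$ form the closure of $C\cB$.

Now let $\gamma$ be as in $(*)$, and put $y=\gamma(C)$ and $\lambda=\ip{C,y}$. Then $\lambda\in\cZ$, $\norm{\lambda}\le1$, and $\norm{z\lambda}_2^2\ge\delta/2$. By the mean ergodic theorem, the closed convex hull of the $\cL$-components of the vectors $U_v(y)$ contains $C\lambda$. By convexity and \eqref{eq: scalar estimates},
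\begin{align*}
\sup_vG_\lambda(U_v(y))\ge G_\lambda(C\lambda)
&=\tfrac12\tau\bigl(\ip{h,S}^2|\lambda|^2\bigr)+\kappa\,\tau\bigl(\ip{f,S}|\lambda|^2\bigr)\\
&\ge\tfrac12\theta^2\bigl((1-\kappa)\norm{z\lambda}_2^2-K\theta\bigr)\ge2c_1,
\end{align*}
where $c_1=\theta^2(1-\kappa)\delta/16$.

\smallskip
\emph{Step 4: proof of $(*)$.} Put $s=c_1/10$ and $c=s^2c_1/4$. These numbers do not depend on $\gamma$. Choose $v$ with $G_\lambda(U_v(y))\ge c_1$. Since $\gamma$ is admissible, Step 2 applies to $U_v(y)$ for $j$ large enough. As $\ip{C,U_v(y)}=\lambda$, inequality \eqref{eq: gain} gives
\[
\liminf_m\Psi\bigl(\beta_mU_v(y)\bigr)\ge\Psi(y)+2c.
\]
Let $\gamma_m=\sigma_v^{-1}\beta_m\sigma_v\gamma$. Then
\[
U_v(\gamma_m(C))=v_1^*\,\beta_m\sigma_v(y)\,v_2^*,\qquad\beta_mU_v(y)=\beta_m(v_1^*)\,\beta_m\sigma_v(y)\,\beta_m(v_2^*).
\]
The difference of these two elements tends to $0$ in $L^2$, because $y$ is a bounded operator and $\beta_m(v_i)\to v_i$. Hence $\Psi(\gamma_m(C))\ge\Psi(y)+c$ for large $m$. Moreover, $\gamma_m$ fixes $S_3,\dots,S_J$, and $|\gamma_m|\le|\gamma|+|\beta_m|<\epsilon$ for large $m$. This proves $(*)$.
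\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: absorption}]
The implication (3) $\Rightarrow$ (2) is immediate.

For (2) $\Rightarrow$ (1), it is enough to show that $L(\F_\infty)'\cap\hM=\cB$. No corner of $L(\F_\infty)$ intertwines into $\cB$ inside $\cB\vt L(\F_\infty)$. By \cite[Theorem 1.1]{IPP2008}, a subalgebra of one side of an amalgamated free product with this property has its relative commutant in that same side. Thus $L(\F_\infty)'\cap\hM=L(\F_\infty)'\cap(\cB\vt L(\F_\infty))=\cB$.

Now assume (1). We first show:
\begin{itemize}
\item[$(**)$] For every $y\in\hM$ and $\epsilon>0$, some admissible $\gamma$ has $|\gamma|<\epsilon$ and $\dist(\gamma(y),\cM)<\epsilon$.
\end{itemize}
We may assume that $y$ is a polynomial in elements of $\cM$ and in $C_i,C_i^*$ for $i\le J$, where $C_i=(S_{2i-1}+\sqrt{-1}\,S_{2i})/\sqrt2$. Apply Proposition~\ref{prop: transfer} to each $C_i$ in turn. This gives $\gamma_i$ that moves $C_i$ close to some $x_i\in\cM$ and fixes the other elements among $C_1,\dots,C_J$. We can take $|\gamma_i|$ so small that $\gamma_i$ hardly moves $x_1,\dots,x_{i-1}$ or the coefficients of $y$. Then $\gamma=\gamma_J\cdots\gamma_1$ sends every letter of $y$ as close to $\cM$ as we wish. Replacing the image of each letter by its expectation onto $\cM$, which has no larger operator norm, proves $(**)$.

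Let $(y_n)$ be an $L^2$-dense sequence in $\hM$ in which every term occurs infinitely often. Start with $\vartheta_0=\id$. Given $\vartheta_{n-1}$, apply $(**)$ to $\vartheta_{n-1}^{-1}(y_n)$. We obtain an admissible $\gamma_n$ and $x_n\in\cM$ such that $\vartheta_n=\vartheta_{n-1}\gamma_n^{-1}$ satisfies
\[
\norm{\vartheta_n(x_n)-y_n}_2<2^{-n},\qquad|\gamma_n|<2^{-n}\epsilon,\qquad\norm{\gamma_n^{-1}(x_i)-x_i}_2<2^{-n}\quad(i<n).
\]
Choose $v_n$ implementing $\gamma_n^{-1}$ on $\cM_2$, with $\norm{v_n-1}_2<2^{-n}\epsilon$. Then $\vartheta_n$ is implemented on $\cM_2$ by $u_n=\vartheta_{n-1}(v_n)u_{n-1}$, where $u_0=1$. These unitaries converge in $L^2$ to a $\cB$-central unitary $u$ with $\norm{u-1}_2<\epsilon$.

Hence $\vartheta_n|_\cM$ converges pointwise in $L^2$ to a trace-preserving embedding $\vartheta:\cM\to\hM$, which is the identity on $\cM_1$ and equals $\Ad u$ on $\cM_2$. In particular, $\cM_1$ and $u\cM_2u^*$ are free over $\cB$. Finally, $\norm{\vartheta(x_n)-y_n}_2\le2^{1-n}$. So the von Neumann algebra $\vartheta(\cM)$ is $L^2$-dense in $\hM$, and hence equal to it.
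\end{proof}

\section{Crossed products by free groups}\label{sec: crossed}

We now turn to crossed products, where the hypotheses of Theorem~\ref{thm: absorption} reduce to a single dynamical condition. Let $\sigma$ be a trace-preserving action of a countable group $\Gamma$ on $\cB$, and let $u_g$ be the canonical unitaries of $\cB\rtimes_\sigma\Gamma$.

Following Kallman \cite{Kallman1969}, let $p_g\in\cZ$ be the largest $\sigma_g$-invariant central projection on which $\sigma_g$ is inner. Then $p_{aga^{-1}}=\sigma_a(p_g)$ and $p_gp_h\le p_{gh}$. The \emph{free part} of the action is the invariant projection
\[
z_\sigma=1-\bigvee_{g\ne1}p_g.
\]
The $g$th Fourier coefficient of a $\cB$-central element is supported on $p_g$. Conversely, $\cB u_g$ contains a $\cB$-central unitary of the corner by $p_g$. So $z_\sigma$ is the largest projection $z\in\cZ$ such that $(\cB'\cap(\cB\rtimes_\sigma\Gamma))z=\cZ z$.

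The \emph{full group} $[\sigma]$ consists of the automorphisms $\alpha$ of $\cB$ for which there are projections $z_g\in\cZ$ with sum $1$ and unitaries $b_g\in\cB$ such that $\alpha=\Ad b_g\circ\sigma_g$ on $\cB z_g$. By Fourier expansion, these are exactly the automorphisms implemented by unitaries of $\cB\rtimes_\sigma\Gamma$. For abelian $\cB$, this is the full group of the orbit equivalence relation. For a factor, it is the preimage in $\Aut(\cB)$ of the image of $\Gamma$ in $\Out(\cB)$.

\begin{theorem}\label{thm: crossed products}
Let $2\le m,n\le\infty$, and let $\sigma$ and $\sigma'$ be trace-preserving actions of $\F_m$ and $\F_n$ on $\cB$. Then $\cB\rtimes_\sigma\F_m$ and $\cB\rtimes_{\sigma'}\F_n$ are isomorphic over $\cB$ if and only if $[\sigma]=[\sigma']$ and $z_\sigma=z_{\sigma'}$.
\end{theorem}

\begin{corollary}\label{cor: groups}
Let $\Lambda$ be a countable group, and let $\F_m$ and $\F_n$, with $m,n\ge2$, act on $\Lambda$ by automorphisms. Suppose that the two homomorphisms to $\Out(\Lambda)$ have the same image and that neither is injective. Then $L(\Lambda\rtimes\F_m)\cong L(\Lambda\rtimes\F_n)$.
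\end{corollary}

Indeed, the two actions on $L(\Lambda)$ have the same full group, and both have free part $0$.

\begin{remark}
For example, $L(\Z^d\rtimes\F_n)$ is the same algebra for all surjections $\F_n\to\mathrm{SL}_d(\Z)$, $d\ge2$. By contrast, for free subgroups $\F_n\subseteq\mathrm{SL}_2(\Z)$ of finite index, the factor $L(\Z^2\rtimes\F_n)$ determines $n$ \cite{Gaboriau2002,Popa2006}. As another example, for any trace-preserving automorphism $\alpha$ of $\cB$, the $n$-fold free powers of $\cB\rtimes_\alpha\Z$ over $\cB$ are isomorphic for all $2\le n\le\infty$.
\end{remark}

We first check when Theorem~\ref{thm: absorption} applies. This can be done for any free product of groups.

\begin{proposition}\label{prop: free products of groups}
Let $\Gamma=G_1*G_2$, where $G_1$ and $G_2$ are nontrivial countable groups, not both of order $2$. Let $\cM=\cB\rtimes_\sigma\Gamma$. Then $\cM\cong\hM$ over $\cB$ if and only if $z_\sigma=0$.
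\end{proposition}

\begin{proof}
If $z_\sigma\ne0$, then $(\cB'\cap\cM)z_\sigma$ is abelian and $(\cB'\cap\hM)z_\sigma$ is not. So assume that $z_\sigma=0$, and write $\cM=(\cB\rtimes G_1)*_\cB(\cB\rtimes G_2)$.

We use the action of $\Gamma$ on the ends of its Bass--Serre tree. Edge stabilizers are trivial, so an element $g\ne1$ fixes at most two ends. An element $a\ne1$ whose normal form has even length is hyperbolic, with attracting end $aaa\cdots$. If $g$ does not fix the repelling end of $a$, then $a^kg^{\pm1}a^{-k}$ converges to the attracting end. Thus, for large $k$, the normal form of $a^kga^{-k}$ begins with any prescribed initial segment of $aaa\cdots$ and ends with the inverse of that segment.

Let $z_0\in\cZ$ be a nonzero projection. After shrinking it, we have $z_0\le p_g$ for some $g\ne1$. Choose elements $a,a',b$ of even length whose repelling ends are not fixed by $g$, such that $a$ and $a'$ begin in $G_1$ and have different attracting ends, while $b$ begins in $G_2$. This is possible because, for distinct words $d,d'$ of length two beginning in the same group, the elements $d^pd'$ have pairwise distinct attracting ends and pairwise distinct repelling ends.

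By Poincar\'e recurrence, every nonzero projection $q\in\cZ p_g$ satisfies $q\,\sigma_a^k(q)\ne0$, and hence $q\,p_{a^kga^{-k}}\ne0$, for arbitrarily large $k$. The same holds for $a'$ and $b$. Applying this three times, we find a nonzero $z\le z_0$ in $\cZ$ with $z\le p_xp_{x'}p_y$, where $x,x',y$ are conjugates of $g$ by large powers of $a,a',b$ respectively. Put
\[
h_1=xyx'y,\qquad h_2=x'yxy.
\]
These products are reduced as written. They have the same length, begin in $G_1$, end in $G_2$, and are distinct. Choose unitaries $b_i\in\cB z$ implementing $\sigma_{h_i}$ on $\cB z$. The elements $e_i=b_i^*u_{h_i}$ are $\cB$-central unitaries of $z\cM z$, of the same type $(1,2)^k$, with $\ip{e_i,e_j}=\delta_{ij}z$. Thus the product is nondegenerate.

Finally, let $t=\sum_ht_hu_h$ commute with $\cB'\cap\cM$. It commutes with $z$, $e_1$ and $e_2$. So the square-summable function $h\mapsto\norm{zt_h}_2$ is invariant under conjugation by $h_1$ and $h_2$. If $zt_h\ne0$, then $h$ commutes with nontrivial powers of both $h_1$ and $h_2$. It therefore fixes their two attracting ends and the repelling end of $h_1$. These three ends are distinct, so $h=1$. Hence $zt\in\cB$. As $z_0$ was arbitrary, $t\in\cB$, and Theorem~\ref{thm: absorption} applies.
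\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: crossed products}]
Write $\cM$ and $\cM'$ for the two crossed products. We described $[\sigma]$ and $z_\sigma$ in terms of the inclusion $\cB\subseteq\cM$, so the conditions are necessary. Conversely, assume that they hold. The projection $z_\sigma$ is central in both crossed products, so we may treat the cases $z_\sigma=1$ and $z_\sigma=0$ separately. Let $t_j\in\cM'$ be the canonical unitaries of the free generators of $\F_n$. Choose unitaries $v_j\in\cM$ that implement the same automorphisms of $\cB$.

Suppose that $z_\sigma=1$. The $v_j$ define a homomorphism $h\mapsto v_h$ on $\F_n$, with $v_h$ implementing $\sigma'_h$. For $h\ne1$, the element $E(v_h)$ intertwines $\sigma'_h$ with the identity, so it vanishes by freeness. We thus obtain a trace-preserving embedding $\cM'\to\cM$ over $\cB$. Since $\sigma_g\in[\sigma']$, its image contains a unitary implementing $\sigma_g$. That unitary differs from $u_g$ by an element of $\cB'\cap\cM=\cZ$, so the embedding is onto.

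Suppose that $z_\sigma=0$. We claim that
\begin{equation}\label{eq: Tietze}
\cM*_\cB\cM'\cong\cM*_\cB(\cB\vt L(\F_n))\quad\text{over }\cB.
\end{equation}
The left side is generated by $\cM$ and the $t_j$. Its trace is determined by the trace of $\cM$, the relations $t_jbt_j^*=v_jbv_j^*$ for $b\in\cB$, and the vanishing of the trace on all words
\[
x_0t_{j_1}^{\varepsilon_1}x_1\cdots t_{j_r}^{\varepsilon_r}x_r\qquad(r\ge1,\ x_i\in\cM,\ \varepsilon_i=\pm1)
\]
in which $E(x_i)=0$ whenever $j_i=j_{i+1}$ and $\varepsilon_i=-\varepsilon_{i+1}$. Let $c_j$ be the canonical generators of $L(\F_n)$ on the right side. They satisfy the same vanishing rule. Since $\Ad v_j$ commutes with $E$, so do the unitaries $v_jc_j$. Thus $t_j\mapsto v_jc_j$ defines the isomorphism \eqref{eq: Tietze}.

By Proposition~\ref{prop: free products of groups}, $\cM\cong\hM$ over $\cB$. Since $\F_\infty*\F_n\cong\F_\infty$, the right side of \eqref{eq: Tietze} is isomorphic to $\cM$ over $\cB$. By symmetry, $\cM*_\cB\cM'$ is also isomorphic to $\cM'$ over $\cB$.
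\end{proof}

\section{On convolution powers of the semicircular law}\label{sec: powers}

The generators absorbed in Theorem~\ref{thm: absorption} have variance $\id_\cB$. The $\eta$-convolution power of their law is the semicircular law of variance $\eta$ \cite{ABFN2013}, and it is natural to ask which of these can be absorbed too. Let $\eta:\cB\to\cB$ be normal, completely positive, and symmetric, meaning that $\tau(\eta(a)b)=\tau(a\eta(b))$. Then $\cH_\eta=\cB\otimes_\eta L^2(\cB)$ is a real bimodule, and a semicircular element of variance $\eta$ generates $\Phi(\cB,\cH_\eta)$ over $\cB$.

\begin{theorem}\label{thm: semicircular}
Let $\cB$ be a factor, and let $\cM$ satisfy the equivalent conditions of Theorem~\ref{thm: absorption}. Suppose that $\cH_\eta$ is a direct sum of bimodules of finite left and right dimension. Then $\cM*_\cB\Phi(\cB,\cH_\eta)\cong\cM$ over $\cB$ if and only if every irreducible summand of $\cH_\eta$ occurs in $L^2(\cM)$.
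\end{theorem}

\begin{proof}
Necessity is clear, because $\cH_\eta$ is contained in the $L^2$ space of the free product.

Conversely, let $\cX=qL^2(\cB)^{\oplus N}$ be an irreducible summand, with left action $\varphi$. Since $\cX$ occurs in $L^2(\cM)$, there is a nonzero column $v\in qL^2(\cM)^{\oplus N}$ with $\varphi(b)v=vb$. After truncating as in Lemma~\ref{lem: letters}, we may assume that its entries lie in $\cM$. For each unitary $r\in\cB'\cap\cM$, the column $(1_N\otimes r)v$ satisfies the same relation. It therefore defines a $\cB$-$\cM$-bimodule map
\[
L^2(\cM)\to qL^2(\cM)^{\oplus N}=\cX\otimes_\cB L^2(\cM).
\]
The join of the left supports of these columns commutes with $1_N\otimes(\cB'\cap\cM)$. By condition (1) of Theorem~\ref{thm: absorption}, it lies in $M_N(\cB)$. It also commutes with $\varphi(\cB)$, so it equals $q$ by irreducibility. Hence $\cX\otimes_\cB L^2(\cM)$ embeds in a multiple of $L^2(\cM)$ as a $\cB$-$\cM$-bimodule. Tensoring on the left with $L^2(\cM)$ and summing over $\cX$, we see that $\cL=\Ind\cH_\eta$ embeds in $\cK^{\oplus\infty}$.

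It follows that $\cL^{\oplus\infty}\oplus\cK^{\oplus\infty}\cong\cK^{\oplus\infty}$ as $\cM$-bimodules. For any real bimodule $\cL_0$, the real bimodule $\cL_0\oplus\cL_0$ is isomorphic to $\cL_0\oplus\overline{\cL_0}$ with the flip involution, and so it does not depend on the involution of $\cL_0$. Both sides above are isomorphic to their own doubles, so they are isomorphic as real bimodules. Adding one more copy of $\cL$ gives $\cL\oplus\cK^{\oplus\infty}\cong\cK^{\oplus\infty}$ as real bimodules. By Theorem~\ref{thm: absorption} and \eqref{eq: induction}, we obtain the following isomorphisms over $\cB$:
\[
\cM*_\cB\Phi(\cB,\cH_\eta)\cong\hM*_\cB\Phi(\cB,\cH_\eta)=\Phi(\cM,\cK^{\oplus\infty}\oplus\cL)\cong\Phi(\cM,\cK^{\oplus\infty})=\hM\cong\cM.\qedhere
\]
\end{proof}

\end{document}
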